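\documentclass[12pt]{article}
\usepackage{amssymb,amsfonts,amsthm,amsmath,mathrsfs}
\usepackage[margin=1in]{geometry}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}{Definition}
\newtheorem{Remark}{Remark}

\newcommand{\X}{\mathsf{X}}
\newcommand{\Y}{\mathsf{Y}}
\newcommand{\bA}{\mathsf{A}}
\newcommand{\bK}{\mathsf{K}}
\newcommand{\bT}{\mathsf{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cV}{\mathscr{V}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\rr}{\mathsf{r}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\ah}{\hat{\mathsf{a}}}
\newcommand{\bchi}{\boldsymbol{\chi}}
\newcommand{\ind}{\mathrm{ind}}
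\newcommand{\rk}{\mathrm{rk}\,}
\newcommand{\Stab}{\mathrm{Stab}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\ul}{\underline}

\begin{document}
\title{Exact factorization of elliptic stable envelopes\\ and a criterion for $3D$-mirror symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a $3D$-mirror pair $\X,\X^!$, Kononov and Smirnov factored the $q\to0$ limit of the elliptic stable envelope into $K$-theoretic stable envelopes, and deduced an identity between wall $R$-matrices. We give a factorization for every $q$, as an infinite product of $K$-theoretic $R$-matrices of the cyclic fixed loci in $\X$ and $\X^!$. For symplectic resolutions with isolated fixed points, we prove that it holds if and only if two conditions in ordinary cohomology hold: the envelopes agree to first order in $\log\hbar$, and the $R$-matrices of the two sides commute. Mirror symmetry is not assumed; it is a consequence.

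For pairs of minuscule type the second condition follows from the first. For such pairs the exact factorization, mirror symmetry and the identity of Kononov and Smirnov are therefore equivalent. For $\Hilb^n(\CC^2)$ we verify both conditions.
\end{abstract}

\section{Introduction}

\subsection{}
Three-dimensional $\mathcal N=4$ gauge theories come in mirror pairs, and their spaces of vacua give pairs of symplectic resolutions $\X,\X^!$. The duality exchanges the equivariant parameters $a$ with the K\"ahler parameters $z$. It also matches the torus fixed points, which we assume to be isolated.

Let $T(z,a)$ be the normalized matrix of fixed point restrictions of the elliptic stable envelopes \cite{AO} of $\X$, for the curve $\CC^\times/q^\ZZ$. Let $T^!(z,a)$ be the transpose of the same matrix for $\X^!$. By {\it mirror symmetry} we mean the identity
\begin{equation}\label{MS}
T=T^!.
\end{equation}
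It is known for cotangent bundles of Grassmannians and full flag varieties \cite{RSVZ1,RSVZ2,RW}, for hypertoric varieties \cite{SZ}, and for bow varieties of finite type $A$ \cite{BR}. Each proof uses the structure of the family in question.

\subsection{}
Rational slopes $w$ and $s$ define cyclic groups acting on $\X$ and $\X^!$, with fixed loci $\X_w\subset\X$ and $\Y_s\subset\X^!$. Assuming (\ref{MS}), Kononov and Smirnov \cite[Theorems 3, 4]{KS} proved that
\begin{equation}\label{KSlim}
\lim_{q\to0}T(zq^s,a)=Z\cdot A,
\end{equation}
where $Z$ and $A$ are matrices of $K$-theoretic stable envelopes of $\Y_s$ and $\X$. They deduced the {\it wall identity} \cite[Theorem 6]{KS}: up to a diagonal conjugation, crossing the wall $s$ on $\X$ is the same as passing between small anti-ample and small ample slopes on $\Y_s$.

We ask whether $T$ itself, and not only its limit, is assembled from the $K$-theory of the two sides. We also ask whether the wall identity implies mirror symmetry.

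\subsection{}
Let $R^{s,w}$ be the $K$-theoretic $R$-matrix of $\X_w$ with slope $s$, evaluated at $aq^{-w}$. Let $B^{s,w}$ be the transposed $R$-matrix of $\Y_s$ with slope $w$, evaluated at $zq^{-s}$. Both are conjugated by explicit monomials, see Section \ref{secdata}. The {\it exact factorization} is the formula
\begin{equation}\label{product}
T(z,a)=G^!_s(z)^{-1}\Big(\mathop{\overrightarrow{\prod}}_{w'<w}R^{s,w'}\Big)\Big(\mathop{\overleftarrow{\prod}}_{s'<s}B^{s',w}\Big)\,G_w(a)^{-1},
\qquad |z|=|q|^s,\ \ |a|=|q|^w .
\end{equation}
Here $w'$ increases and $s'$ decreases from left to right, and $G_w,G^!_s$ are explicit diagonal ratios of $q$-Pochhammer symbols.

Our main result, Theorem \ref{main}, applies to any pair $\X,\X^!$ for which $T$ and $T^!$ have the same quasiperiods. It says that {\it the following are equivalent, and that they imply mirror symmetry}:
\begin{itemize}
\item the exact factorization (\ref{product});
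\item the identities $B^{s,w-}R^{s-,w}=R^{s+,w}B^{s,w+}$ between rational matrices, of which there are finitely many up to periodicity;
\item two conditions in ordinary cohomology: (F) $T$ and $T^!$ agree to first order in $h=\log\hbar$, and (C) the cohomological $R$-matrices of the loci $\X_w$ commute with those of the loci $\Y_s$, twisted by suitable roots of unity.
\end{itemize}
The limit (\ref{KSlim}) is the leading term of (\ref{product}). The wall identity is a boundary value of the identities in the second item.

\subsection{}
In Section \ref{secmin} we show that (F) implies (C) for all pairs of {\it minuscule type}. This class contains the Langlands dual Springer resolutions and the smooth hypertoric pairs. For such pairs the hypothesis of \cite{KS} gives the stronger conclusion (\ref{product}), and the converse of their theorem holds: the wall identity, even modulo $h^2$, implies mirror symmetry.

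In Section \ref{sechilb} we check (F) and (C) directly for $\Hilb^n(\CC^2)$, the main example of \cite{KS}. So (\ref{product}) holds there unconditionally.

We do not know whether (F) implies (C) for every pair. By Theorem \ref{main}, this cohomological statement would give both (\ref{product}) and the converse in general.

\subsection{}
The shape of (\ref{product}) is suggested by earlier work. For Nakajima varieties, Aganagic and Okounkov \cite{AO} identified $T$ with a connection matrix of $q$-difference equations, and Okounkov and Smirnov \cite{OS} factored these equations into wall-crossing operators which intertwine $R$-matrices. The idea that the wall-crossing operators are the $R$-matrices of $\Y_s$ is due to Kononov and Smirnov, and is developed in \cite{Ko,Sm1,Sm2} with mirror symmetry as an input. Lemma \ref{local} is a finite-$q$ form of the computation in \cite{KS1}. Condition (C) is a geometric analogue of the Howe duality behind \cite{TV}.

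The step from cohomology to $K$-theory is, to our knowledge, new. We show that the first obstruction in powers of $h$ is independent of $q$. It is also modular of positive weight, so it vanishes.

\section{Dual pairs and their $R$-matrices}\label{secdata}

\subsection{}
Let $\X$ be a conical symplectic resolution with an action of a torus $\bT$, which contains the contracting torus and scales the symplectic form by a character $\hbar=e^h$. Let $\bA\subset\bT$ be the subtorus preserving the form. We assume that $\X^\bA$ is finite and fix a polarization, $T\X=T^{1/2}+\hbar^{-1}(T^{1/2})^\vee$. We split $\mathrm{Lie}\,\bT=\mathrm{Lie}\,\bA\oplus\CC$ over $\mathbb Q$, so rational powers of $\hbar$ are allowed. The K\"ahler torus is $\bK=\mathrm{Pic}(\X)\otimes\CC^\times$.

Fix a cocharacter $\sigma$ in a chamber of $\bA$, and an ample equivariant line bundle $\cL$. The latter defines a cocharacter $\theta$ of $\bK$. We restrict all functions to the points $\sigma(a)$ and $\theta(z)$, so that {\it $a$ and $z$ are scalars}. The rays through such $\sigma,\theta$ are dense in open cones. Hence (\ref{MS}) for all $\sigma,\theta$ is the same as (\ref{MS}) on the full tori.

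Weights are written $u=a^v\hbar^m$. Let $N^\pm_p$ be the parts of $T_p\X$ with $\pm v>0$, and let $\ind_p$ be the part of $T^{1/2}_p$ with $v>0$. Matrices are indexed by $\X^\bA$, and functions of a fixed point are regarded as diagonal matrices. In particular, we define $\chi$ and $\ell$ by $\cL=a^\chi\hbar^\ell$. The entry $(p,r)$ of a matrix has {\it degree} $\chi_p-\chi_r$. A matrix $M$ is {\it lower (upper) unipotent} if $M-1$ has only entries of positive (negative) degree.

\subsection{}
Put $q=e^{2\pi i\tau}$ and
$$
(u)_\infty=\prod_{j\ge0}(1-q^ju),\qquad \ah(u)=u^{1/2}-u^{-1/2},\qquad \vartheta(u)=\ah(u)(qu)_\infty(q/u)_\infty .
$$
We extend $\ah$ and $\vartheta$ multiplicatively to virtual characters. By \cite{AO} and \cite[Theorem 1]{Ok2}, there is a unique section $\Stab(p)$ of
$$
\Theta(T^{1/2})\otimes\mathscr U(\cL,z)\otimes\mathscr U(\det T^{1/2},\hbar^{1/2}),\qquad \mathscr U(L,z)=\Theta\big((L-1)(z-1)\big),
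$$
twisted by a line bundle from the base, which is supported on the full attracting set of $p$ and satisfies $\Stab(p)|_p=(-1)^{\rk\ind_p}\vartheta(N^-_p)$. Its poles lie on divisors $z^{\chi_p-\chi_r}\hbar^m\in q^\ZZ$ with $\chi_p>\chi_r$. The third factor only shifts the K\"ahler parameter. The matrix
$$
T_{pr}=\frac{\Stab(p)|_r}{\Stab(r)|_r}
$$
is lower unipotent. Its quasiperiods are governed by the diagonal quadratic form
$$
Q(z,a)=\log z\,\log\cL-\tfrac h2\log\det N^+ .
$$
For rational $w$ put
$$
\mm_w=z^{w\chi}H_w,\qquad H_w=\hbar^{-\frac12\sum_{u\in N^+}\lfloor vw\rceil},\qquad \lfloor x\rceil=\tfrac12(\lfloor x\rfloor+\lceil x\rceil).
$$
Then
\begin{equation}\label{qp}
T(qz,a)=\cL\,T(z,a)\,\cL^{-1},\qquad T(z,qa)=\mm_1T(z,a)\,\mm_1^{-1}.
\end{equation}

\subsection{}
Let $\X^!$ be a second variety with the same kind of data.

\begin{Definition}
$\X,\X^!$ form a {\it dual pair} if we are given isomorphisms $\bA\cong\bK^!$ and $\bK\cong\bA^!$ matching the chambers with the ample cones, an identification $\hbar^!=\hbar^{\pm1}$, and a bijection of fixed points, such that $Q+Q^!$ is a scalar matrix for all $\sigma,\theta$.
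\end{Definition}

This is a condition on weights only, close to the one in \cite{Hi}. It says that the two sides have the same quasiperiods, which is part of the definition of a mirror pair in \cite{KS}. Shifts of the variables by powers of $\hbar$ are absorbed in the splittings of $\bT$ and $\bT^!$. In particular $\chi^!=-\chi$ up to a scalar.

For $\X^!$ the equivariant variable is $z$ and the K\"ahler variable is $a$. We write $T^!(z,a)$ for the {\it transpose} of its restriction matrix. As in \cite{BR}, we allow all matrices of $\X^!$ to be conjugated by one fixed diagonal matrix of signs. The matrix $T^!$ is lower unipotent and satisfies (\ref{qp}).

Let $N$ be a common multiple of the nonzero degrees and of the exponents $v$ of the tangent weights of both varieties. We call the elements of $\frac1N\ZZ$ {\it walls}, and all other real numbers {\it regular}. For a wall $s$ we write $s\pm$ for nearby regular numbers.

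From now on {\it all matrices are expanded in powers of $h$}; poles, limits and convergence refer to each coefficient. The poles of $T$ and $T^!$ then lie on $a^N\in q^\ZZ$ and $z^N\in q^\ZZ$. A matrix is {\it regular in $a$} if it has no poles of the first kind, and {\it regular in $z$} if it has none of the second kind.

\subsection{}
For a wall $w$, let $\X_w$ be the fixed locus of $\sigma(e^{2\pi iw})$, polarized by the invariant part of $T^{1/2}$. For regular $s$, consider its $K$-theoretic stable envelopes of slope $s$ \cite{Ok1,Ok2}, with diagonal restrictions $(-1)^{\rk\ind}\,\ah(N^-)(\det T^{1/2})^{-1/2}$ computed on $\X_w$. Let $\cA^s_w(a)$ be their restriction matrix, normalized like $T$. It is lower unipotent and locally constant in $s$. The degree condition and uniqueness give
\begin{equation}\label{window}
\lim_{a\to0,\infty}a^{-s\chi}\cA^s_w(a)\,a^{s\chi}=1,\qquad \cA^{s+1}_w=\cL\,\cA^s_w\,\cL^{-1}.
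\end{equation}

Similarly, let $\cH_\mu(\alpha)$ be the normalized matrix of the cohomological stable envelopes \cite{MO} of $\X_{1/\mu}$, with diagonal restrictions $(-1)^{\rk\ind}\prod_{N^-}(v\alpha+mh)$. It is a rational function of $h/\alpha$. It equals $1$ at $h=0$, because $\X$, and with it $\X_{1/\mu}$, deforms $\bA$-equivariantly to an affine variety \cite[Section 3.7]{MO}. By the duality of opposite stable bases, the cohomological $R$-matrix of $\X_{1/\mu}$ is the symmetric matrix
$$
\rr_\mu(\alpha)=\cH_\mu\cdot\prod_{u\in N^+,\ \mu|v}\frac{v\alpha+(m+1)h}{v\alpha+mh}\cdot\cH_\mu^\top .
$$
In $K$-theory we put $y=aq^{-w}$ and $\bar u=y^v\hbar^m$, and define
\begin{gather*}
A^{s,w}=\mm_w\,\cA^s_w(y)\,\mm_w^{-1},\qquad
\check A^{s,w}=\mm_w\,\cA^{-s}_w(y)^\top\mm_w^{-1},\qquad
\Delta_w=\prod_{u\in N^+,\ vw\in\ZZ}\frac{1-\hbar\bar u}{1-\bar u},\\
R^{s,w}=A^{s,w}\Delta_w\check A^{s,w},\qquad G_w=\prod_{w'<w}\Delta_{w'} .
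\end{gather*}
The last product runs over walls and makes sense for any real $w$. Up to conjugation by $\mm_w$ and a power of $\hbar$ on each component, $R^{s,w}$ is the transition matrix between the stable bases of $\X_w$ for $\sigma$ and $-\sigma$.

The same constructions for $\X^!$, with $(a,w)$ and $(z,s)$ exchanged, give the loci $\Y_s$ and the matrices $\rr^!_\nu(\zeta)$, $\Delta^!_s$, $G^!_s$. We denote the {\it transposes} of the analogues of $A,\check A,R$ by
$$
Z^{s,w},\qquad \check Z^{s,w},\qquad B^{s,w}=\check Z^{s,w}\Delta^!_sZ^{s,w}.
$$
Here $s$ is a wall and $w$ is regular. The words ``by symmetry'' will mean exchanging $\X$ with $\X^!$ and transposing.

\subsection{}
A pair of walls $(s,w)$ is called a {\it vertex}. At a vertex we write
$$
x=zq^{-s},\qquad y=aq^{-w},\qquad \xi=(z^wy^s)^\chi=(x^wa^s)^\chi,\qquad \ul M=\xi^{-1}M\xi .
$$
We record three properties of these matrices.
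\begin{itemize}
\item[(R1)] $A^{s,w}$ is lower and $\check A^{s,w}$ is upper unipotent, and both are locally constant in $s$. Each has the form $z^{w\chi}M(y)z^{-w\chi}$, where $M$ is rational and independent of $q$, its poles in $\CC^\times$ satisfy $y^N=1$, and $y^{-s\chi}My^{s\chi}\to1$ as $y\to0,\infty$.
\item[(R2)] The substitutions $(s,z)\mapsto(s+1,qz)$ and $(w,a)\mapsto(w+1,qa)$ conjugate them by $\cL$ and by $\mm_1$ respectively.
\item[(R3)] At a vertex put $W^{s,w}=A^{s+,w}(A^{s-,w})^{-1}$ and $\check W^{s,w}=(\check A^{s+,w})^{-1}\check A^{s-,w}$. Then $\ul W$ and $\ul{\check W}$ depend only on $h$.
\end{itemize}
The first two restate (\ref{window}). The third holds because a transition matrix between stable bases for one chamber is a Laurent polynomial, while $\ul W$ and $\ul{\check W}$ are bounded at $y=0,\infty$. The matrices $A,\check A$ are single-valued in $z$, since $w\chi$ is constant modulo $\ZZ$ on each component of $\X_w$.

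The matrices $\ul R^{s\pm,w}$ depend only on $y$ and $h$, and they are bounded at $y=0,\infty$. By (R1), $\ul A^{s+,w}$ and $\ul{\check A}^{s-,w}$ equal $1$ at $y=0$. Therefore
\begin{equation}\label{bdry}
WR^{s-,w}=R^{s+,w}\check W,\qquad \ul R^{s-,w}\big|_{y=0}=\ul W^{-1},\qquad \ul R^{s+,w}\big|_{y=0}=\ul{\check W}^{-1}.
\end{equation}
Let $V^{s,w},\check V^{s,w}$ be the inverse transposes of the matrices $W,\check W$ of $\X^!$. They are lower and upper unipotent respectively, and by symmetry
\begin{equation}\label{bdryB}
\ul B^{s,w-}\big|_{x=0}=\ul V,\qquad \ul B^{s,w+}\big|_{x=0}=\ul{\check V}.
\end{equation}
Since $\X_{-w}=\X_w$ and $H_{-w}=H_w^{-1}$, the definitions give
\begin{equation}\label{flip}
\ul{\check W}^{s,w}=(\ul W^{-s,-w})^\top,\qquad \ul{\check V}^{s,w}=(\ul V^{-s,-w})^\top .
\end{equation}
In this notation the wall identity of \cite{KS} reads
\begin{equation}\label{wall}
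W^{s,0}=V^{s,0}\quad\textrm{for all walls } s.
\end{equation}

\section{Poles and modularity of the restriction matrices}

\subsection{}
Near an $N$-torsion point we use the coordinates
\begin{equation}\label{coord}
\log a=2\pi i(w\tau+w')+\alpha,\qquad \log z=2\pi i(s\tau+s')+\zeta,
\end{equation}
where $w,w',s,s'$ are walls. Let $\mu$ be the least common denominator of $w,w'$, and $\nu$ that of $s,s'$. Suppose that the coefficient of $h^j$ in a matrix has a pole of total order at most $j$, for every $j$. Keeping only the terms of order exactly $j$ gives the {\it leading part} of the matrix. Leading parts multiply.

Put $D=\vartheta(\hbar N^+)/\vartheta(N^+)$ and $\check T(z,a)=T(z^{-1},a)^\top$.

\begin{Lemma}\label{local}
Let $w$ be a wall and let $s$ be regular.

{\rm(a)} $T\equiv\cA^s_w\equiv1$ modulo $h$. The leading part of $\cA^s_w(y)$ at $\alpha=0$ is $\cH_\mu(\alpha)$.

{\rm(b)} Near the circle $|a|=|q|^w$ there are matrices $U,\check U$, regular in $a$, such that
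\begin{equation}\label{lattice}
T=U\,A^{s,w}\,G_w^{-1},\qquad D\check T=G_w\Delta_w\check A^{s,w}\,\check U .
\end{equation}
\end{Lemma}

\begin{proof}
Poles occur only at torsion points, so we work near $\alpha=h=0$. The stalk of the elliptic cohomology of $\X$ there is the equivariant cohomology of $\X_{1/\mu}$, with coefficients extended to holomorphic germs in $\alpha,h$ \cite[Section 2]{AO}. The same ring is the stalk of the $K$-theory of $\X_w$ at $y=e^{2\pi iw'}$. Call a diagonal matrix a {\it unit} if it consists of the fixed point restrictions of an invertible element of this ring. The classes supported on the attracting set form an ideal, and the cohomological stable envelopes are a basis of it. Hence $\cH_\mu\Phi\cH_\mu^{-1}$ is holomorphic for every unit $\Phi$.

Let $\vartheta^\circ$ be defined like $\vartheta$, except that each factor with $\mu|v$ is divided by $v\alpha+mh$. It gives the restrictions of a local generator of the bundle $\Theta$. Define $\ah^\circ$ in the same way, with $\bar u$ in place of $u$. Expanding the elliptic and $K$-theoretic envelopes in the cohomological basis gives
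\begin{equation}\label{expand}
\begin{aligned}
T&=U_1\cH_\mu\cE,&\cE&=\pm\,\vartheta^\circ(T^{1/2}-N^-)\;z^{-w\chi}\,\hbar^{-\frac w2\sum_{T^{1/2}}v},\\
\cA^s_w(y)&=U_2\cH_\mu\cE',&\cE'&=\pm\,\ah^\circ\big((T^{1/2}-N^-)_{vw\in\ZZ}\big),
\end{aligned}
\end{equation}
with $U_1,U_2$ holomorphic in $\alpha,h$. The monomial in $\cE$ is a local generator of the product of the two bundles $\mathscr U$. The sign in $\cE$ has a factor $-1$ for each weight of $\ind$ with $\mu\nmid v$. The sign in $\cE'$ counts only those which also have $vw\in\ZZ$.

The character $T^{1/2}-N^-$ is a sum of differences $u-(\hbar u)^{-1}$, where $u$ runs over $\ind$ and possibly over some weights with $v=0$. Hence $\cE'=1$ at $h=0$. By (\ref{expand}), $T$ and $\cA^s_w$ have no poles in $a$ at $h=0$, so they equal $1$ there by (\ref{qp}) and (\ref{window}). Then $U_2=1$ at $h=0$ too, and (a) follows.

For (b), let $f,f'\in(0,1]$ be congruent to $vw$ and $-vw$ modulo $1$. Quasiperiodicity gives
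$$
\vartheta(u)=(-1)^{\lceil vw\rceil}\,q^{-(v^2w^2+f(1-f))/2}\;\bar u^{-\lfloor vw\rceil}\,(q^f\bar u)_\infty(q^{f'}/\bar u)_\infty
\cdot\begin{cases}\ah(\bar u),&vw\in\ZZ,\\ 1,&vw\notin\ZZ.\end{cases}
$$
We use this to compute $\cE/\cE'$ up to units. The monomials of a difference $u-(\hbar u)^{-1}$ give $\hbar^{\lfloor vw\rceil}$, with a sign $-1$ exactly when $vw\notin\ZZ$. These signs cancel the signs from (\ref{expand}). The powers of $\hbar$ multiply to $H_w^{-1}\hbar^{\frac12\sum_{T^{1/2}}\lfloor vw\rceil}$, and $\sum_{T^{1/2}}(\lfloor vw\rceil-vw)$ is locally constant on $\X_w$. The infinite products coming from $T^{1/2}$ form a unit, since $f$ is constant on each isotypic part of $T^{1/2}|_{\X_w}$. Those coming from $N^-$, divided by the unit $\prod_{T\X}(q^f\bar u)_\infty$, give
$$
\prod_{u\in N^+}\frac{(q^f\hbar\bar u)_\infty}{(q^f\bar u)_\infty}=G_w .
$$
Thus $\cE/\cE'=\mm_w^{-1}G_w^{-1}$ up to a unit, which proves the first formula in (\ref{lattice}).

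The same expansion gives $D=H_w^2G_w^2\Delta_w$ up to a unit. The first formula, taken at $z^{-1}$ with slope $-s$ and transposed, shows that $\check T$ is $G_w^{-1}H_w^{-1}z^{w\chi}\cA_w^{-s}(y)^\top$ times a matrix regular in $a$. Multiplying these two expressions gives the second formula.
\end{proof}

\subsection{}
Consider an element of $SL_2(\ZZ)$ with bottom row $(\mathsf c,\mathsf d)$, and put $\jmath=\mathsf c\tau+\mathsf d$ and $\lambda=\mathsf c/(2\pi i\jmath)$. It acts on $\tau$ as usual and divides $\log z$, $\log a$, $h$ by $\jmath$. We claim that under this substitution
\begin{equation}\label{modular}
T\longmapsto e^{-\lambda Q}\,T\,e^{\lambda Q}.
\end{equation}
Indeed, the elliptic curve is unchanged, so the stable envelope is unchanged by uniqueness. Only the trivializations by theta functions change: $\vartheta(u)$ is multiplied by $e^{\lambda(\log u)^2/2}$ and by a constant. The constants cancel in (\ref{expand}), because $T^{1/2}-N^-$ and its part with $\mu|v$ have rank zero. The exponents add up to $Q$ modulo scalars, because
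$$
\sum_{T^{1/2}-N^-}(\log u)^2=-h\sum_{T^{1/2}-N^-}\log u .
$$
For a dual pair, $T^!$ satisfies (\ref{modular}) as well.

We say that a matrix $\phi(z,a,\tau)$ has {\it weight $k$} if $h^k\phi$ satisfies (\ref{qp}) and (\ref{modular}) modulo $h^{k+1}$. The {\it double principal part} of a germ at a point (\ref{coord}) is the sum of its terms $\zeta^{-i}\alpha^{-j}$ with $i,j\ge1$. Equivalently, it is the class of the germ modulo germs regular in $a$ and germs regular in $z$. So weight also makes sense for a collection of double principal parts at all $N$-torsion points.

\begin{Lemma}\label{rigid}
{\rm(a)} Let $\phi$ be a collection of double principal parts of weight $k$. If $\ul\phi$ is independent of $\tau$ and nonzero at some point, then its terms of highest order at that point have $i+j=k$.

{\rm(b)} Let $\phi$ be a matrix of weight $k$ with a simple pole along $\alpha=0$. If the residue is $z^{w\chi}\varkappa z^{-w\chi}$ with $\varkappa\ne0$ independent of $z$ and $\tau$, then $k=1$.
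\end{Lemma}

\begin{proof}
For an entry of degree $n$, and for arbitrary $|z|=|q|^s$, $|a|=|q|^w$, the quantity
$$
|\phi_{pr}|\;|q|^{-nsw}\,(\mathrm{Im}\,\tau)^{k/2}
$$
is invariant under the shifts and the modular substitutions. An element of $SL_2(\ZZ)$ congruent to $1$ modulo $N$ fixes the $N$-torsion points of the curve. It divides $\zeta,\alpha$ by $\jmath$ and $\mathrm{Im}\,\tau$ by $|\jmath|^2$. So it multiplies the absolute value of the coefficient in question by $|\jmath|^{k-i-j}$ in case (a), and by $|\jmath|^{k-1}$ in case (b). The coefficient is a nonzero constant, so the exponent vanishes.
\end{proof}

\subsection{}
The coefficient of $h/\alpha$ in $\cH_\mu$ has only entries of positive degrees divisible by $\mu$. By M\"obius inversion there are unique constant matrices $t_{c,v}$ of degree $cv$, for $c,v\ge1$, such that
$$
\cH_\mu=1-\frac h\alpha\sum_{\mu|v}\sum_c\frac{t_{c,v}}v+O(h^2)\quad\textrm{for all }\mu .
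$$
Define $t^!_{v,c}$ for $\X^!$ in the same way, still expanding in $h$. Let
$$
F(u_1,u_2)=\frac{\vartheta'(1)\,\vartheta(u_1u_2)}{\vartheta(u_1)\,\vartheta(u_2)} .
$$

\begin{Lemma}\label{first}
The following are equivalent: $T\equiv T^!$ modulo $h^2$; the wall identity {\rm(\ref{wall})} holds modulo $h^2$; and $t_{c,v}=-(t^!_{v,c})^\top$ for all $c,v$.
\end{Lemma}

\begin{proof}
Modulo $h^2$ we have
$$
T\equiv1+h\sum_{c,v}t_{c,v}F(z^c,a^{-v}),\qquad
\cA^s_w(y)\equiv1+h\sum_{c,\ vw\in\ZZ}t_{c,v}\frac{y^{v\lceil cs\rceil}}{1-y^v}.
$$
In each formula the two sides have the same poles in $a$ by Lemma \ref{local}, and then they agree by (\ref{qp}) or by (\ref{window}). It follows that
$$
\ul W^{s,0}\equiv1-h\sum_{cs\in\ZZ,\ v}t_{c,v},\qquad \ul V^{s,0}\equiv1+h\sum_{cs\in\ZZ,\ v}(t^!_{v,c})^\top .
$$
Also $F(a^v,z^{-c})=-F(z^c,a^{-v})$. In each degree, M\"obius inversion recovers the $t_{c,v}$ both from the residues of $T$ and from the matrices $W^{s,0}$. This gives the equivalences.
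\end{proof}

\section{Factorization at finite $q$}

\subsection{}
The simplest instance of (\ref{product}) is Kronecker's expansion
$$
F(z,a^{-1})=\sum_{k\ge0}z^{-k}\frac{aq^k}{1-aq^k}-\sum_{k\ge0}a^{-k}\frac{zq^k}{1-zq^k},\qquad |q|<|z|,|a|<1 .
$$
It is the first order term of (\ref{product}) for $\X=\X^!=T^*\mathbb P^1$. The first sum comes from the matrices $R$ and the second from the matrices $B$. The limit $q\to0$ keeps only the two terms with $k=0$.

In general, let $|z|=|q|^s$ and $|a|=|q|^w$ with $s,w$ regular. The connected components of the set of such $(z,a)$ are called {\it cells}. Put
$$
P^{s,w}=\mathop{\overrightarrow{\prod}}_{w'<w}R^{s,w'},\qquad
\Psi^{s,w}=\mathop{\overleftarrow{\prod}}_{s'<s}B^{s',w},\qquad
\Pi=(G^!_s)^{-1}P^{s,w}\,\Psi^{s,w}\,G_w^{-1}.
$$
We have $a^{-s\chi}z^{w'\chi}=(aq^{-w'})^{-s\chi}(zq^{-s})^{w'\chi}$ and $|zq^{-s}|=1$. So (R1) and (R2) give, for some $\epsilon>0$,
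\begin{equation}\label{est}
a^{-s\chi}R^{s,w'}a^{s\chi}=1+O(|aq^{-w'}|^\epsilon),\qquad w'<w .
\end{equation}
Thus $P^{s,w}$ converges to an invertible holomorphic matrix for $0<|a|<|q|^{w_1}$, where $w_1$ is the largest wall below $w$. Moreover $a^{-s\chi}P^{s,w}a^{s\chi}\to1$ as $a\to0$. By symmetry the same holds for $\Psi^{s,w}$ as a function of $z$.

\begin{Theorem}\label{main}
For a dual pair $\X,\X^!$ and any $\sigma,\theta$, the following are equivalent.
\begin{itemize}
\item[\rm(i)] The exact factorization $T=\Pi$ holds on every cell.
\item[\rm(ii)] At every vertex
\begin{equation}\label{flat}
B^{s,w-}R^{s-,w}=R^{s+,w}B^{s,w+}.
\end{equation}
\item[\rm(iii)] The following two conditions hold:
\begin{itemize}
\item[\rm(F)] $t_{c,v}=-(t^!_{v,c})^\top$ for all $c,v$;
\item[\rm(C)] $\rr_\mu(\alpha)$ commutes with $\omega^\chi\,\rr^!_\nu(\zeta)\,\omega^{-\chi}$ for all $\mu,\nu$ dividing $N$ and all $\omega$ with $\omega^{\mu\nu}=1$.
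\end{itemize}
\end{itemize}
If they hold, then $T=T^!$, and $W^{s,w}=V^{s,w}$ at every vertex.
\end{Theorem}

\begin{Remark}
The estimate (\ref{est}) also holds without expanding in $h$, locally uniformly for $h$ near the imaginary axis. So (i) is an identity of convergent products for all $|\hbar|=1$ and all $0<|q|<1$.
\end{Remark}

We prove (i)$\Leftrightarrow$(ii) in this section and (ii)$\Leftrightarrow$(iii) in the next.

\subsection{}
The next statement will be used in an induction, so we prove it to a finite order.

\begin{Proposition}\label{RH}
Suppose that {\rm(\ref{flat})} holds modulo $h^k$ at every vertex. Then modulo $h^k$ we have $V=W$, $\check V=\check W$ and $\Pi=T=T^!$. Moreover, near the torus $|x|=|y|=1$ of a vertex there are holomorphic matrices $g,\check g,g^!,\check g^!$, equal to $1$ at $h=0$, such that modulo $h^k$
\begin{equation}\label{corner}
\begin{gathered}
T=(G^!_s)^{-1}Z^{s,w-}\,g^!g\,A^{s-,w}\,G_w^{-1},\\
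g\,R^{s-,w}=R^{s-,w}\check g,\qquad B^{s,w-}g^!=\check g^!B^{s,w-}.
\end{gathered}
\end{equation}
\end{Proposition}

\begin{proof}
We work modulo $h^k$. Setting $x=0$ in (\ref{flat}) gives $VR^{s-,w}=R^{s+,w}\check V$. By uniqueness of the Gauss decomposition, $V=W$ and $\check V=\check W$.

\smallskip
{\it Step 1: continuation across a wall.} Fix a wall $w$ and a regular $s$, and let $s_1>s_2>\dots$ be the walls below $s$. Write $B_i^\pm=B^{s_i,w\pm}$, $W_i=W^{s_i,w}$ and $\check W_i=\check W^{s_i,w}$. Define $g_m$ and $\check g_m$ by
\begin{equation}\label{tele}
\begin{aligned}
B^-_1\cdots B^-_m&=g_m\,W_1\cdots W_m=g_m\,A^{s,w}(A^{s_m-,w})^{-1},\\
B^+_1\cdots B^+_m&=\check g_m\,\check W_1\cdots\check W_m=\check g_m\,(\check A^{s,w})^{-1}\check A^{s_m-,w}.
\end{aligned}
\end{equation}
Thus $g_m$ is the product of the matrices $B_i^-W_i^{-1}$, each conjugated by $W_1\cdots W_{i-1}$.

Let $z$ lie in a compact subset of $0<|z|<|q|^{s_1}$, and let $\big|\log|y|\big|<\delta$. By (\ref{bdryB}) and $V=W$, the matrix $\ul B_i^-\ul W_i^{-1}-1$ decays exponentially in $i$, at a rate independent of $\delta$. The matrices $\xi^{\pm1}=(z^wy^{s_i})^{\pm\chi}$ grow at most like $e^{O(\delta)i}$. So do the matrices $(W_1\cdots W_i)^{\pm1}$, because the $W_j$ are lower unipotent. Hence for small $\delta$ the sequence $g_m$ converges to an invertible holomorphic matrix $g$. Likewise $\check g_m\to\check g$.

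Iterating (\ref{flat}) gives $B_1^-\cdots B_m^-R^{s_m-,w}=R^{s,w}B_1^+\cdots B_m^+$. By (\ref{tele}) this says $g_mR^{s,w}=R^{s,w}\check g_m$, so $gR^{s,w}=R^{s,w}\check g$. By (R2), $A^{s_m-,w}\to1$ for $|y|>1$ and $\check A^{s_m-,w}\to1$ for $|y|<1$. Therefore
$$
\Psi^{s,w-}=g\,A^{s,w},\qquad \Psi^{s,w+}=\check g\,(\check A^{s,w})^{-1}.
$$
Both continue meromorphically across $|y|=1$, and the continuations satisfy
\begin{equation}\label{glue}
\Psi^{s,w-}\Delta_w=R^{s,w}\,\Psi^{s,w+}.
\end{equation}
We have $P^{s,w+}=P^{s,w-}R^{s,w}$, $G_{w-}=G_w$ and $G_{w+}=G_w\Delta_w$. So the values of $\Pi$ on the two sides of the circle are restrictions of one meromorphic matrix,
\begin{equation}\label{Piloc}
\Pi=(G^!_s)^{-1}P^{s,w-}\,g\,A^{s,w}\,G_w^{-1}.
\end{equation}

\smallskip
{\it Step 2: comparison with $T$.} Fix $z$ with $s$ regular. By (\ref{Piloc}) and (\ref{lattice}), the matrix $C=\Pi T^{-1}$ is holomorphic for $a\in\CC^\times$. It satisfies $C(qa)=\mm_1C(a)\mm_1^{-1}$. In an entry of degree $n$, the coefficient of $a^j$ is therefore annihilated by an element $q^j-z^n\hbar^m$. Since $s$ is regular, this element is invertible unless $j=n=0$. So $C$ has degree zero and is independent of $a$. As $T$ is unipotent, $C$ is the degree zero part of $\Pi$.

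By symmetry, the degree zero part of $\Pi$ is also independent of $z$, and $\Pi=T^!C$. Thus $\Pi=CT=T^!C$ with $C$ constant on each cell.

\smallskip
{\it Step 3: $C=1$.} On a cell we have $(G^!)^{-1}P=CT\cdot G\Psi^{-1}$. For a matrix $M$, let $M^{(j)}$ be the diagonal block of $\Lambda^jM$ on which $\chi$ takes its smallest value. Since $CT$ has no entries of negative degree,
$$
\big((G^!)^{-1}P\big)^{(j)}=C^{(j)}\,\big(G\Psi^{-1}\big)^{(j)} .
$$
By (\ref{est}), $P^{(j)}$ extends holomorphically to $a=0$ with value $1$. The matrix $G^!$ extends to $z=0$ with value $1$. So the average of the left side over a torus on which $|z|$ and $|a|$ are constant equals $1$. In the same way, the average of $(G\Psi^{-1})^{(j)}$ is $1$. Hence $C^{(j)}=1$ for all $j$. Take $j-1$ to be the number of fixed points with $\chi_p$ below a given eigenvalue of $\chi$. Then we see inductively that each block of $C$ is the identity.

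Finally, Step 1 and its symmetric version give $\Psi^{s-,w-}=gA^{s-,w}$ and $P^{s-,w-}=Z^{s,w-}g^!$ near a vertex, together with the two intertwining relations. This proves (\ref{corner}).
\end{proof}

\begin{Remark}\label{axioms}
The proof uses only (R1)--(R3) for the two sides, and the following properties of $T$ and their analogues for $T^!$. For each $z$ with regular $s$, the matrix $T$ is lower unipotent and holomorphic off the circles $|a|=|q|^w$, $w\in\frac1N\ZZ$. It satisfies the second equation of (\ref{qp}) and the first equation of (\ref{lattice}).
\end{Remark}

\begin{Remark}
Let $q\to0$ in (\ref{corner}) with $x,y$ fixed. Then $\ul g$, $\ul g^!$, $G_w$, $G^!_s$ tend to $1$, so $\ul T\to\ul Z^{s,w-}\ul A^{s-,w}$. For $w=0$ this is (\ref{KSlim}).
\end{Remark}

\subsection{}
Proposition \ref{RH} for all $k$ shows that (ii) implies (i) and the last assertion of Theorem \ref{main}.

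Conversely, assume (i) and fix a vertex $(s,w)$. Since $T$ is meromorphic, (\ref{glue}) holds with the slope $s-$ when $|x|$ is slightly larger than $1$, and with the slope $s+$ when $|x|$ is slightly smaller than $1$. At each order in $h$, (\ref{glue}) means that its two sides have the same Laurent coefficients in $y$ after multiplication by a fixed power of $1-y^N$. For the slope $s-$ these coefficients are holomorphic in $z$ across $|x|=1$. So both versions of (\ref{glue}) hold when $|x|$ is slightly smaller than $1$. There $\Psi^{s+,w\pm}=B^{s,w\pm}\Psi^{s-,w\pm}$, and hence
$$
R^{s+,w}B^{s,w+}\Psi^{s-,w+}=B^{s,w-}\Psi^{s-,w-}\Delta_w=B^{s,w-}R^{s-,w}\Psi^{s-,w+}.
$$
This proves (ii).

\section{From cohomology to $K$-theory}

\subsection{}\label{leading}
By Lemma \ref{local}(a), the leading parts of $\ul R^{s\pm,w}$ and $\ul B^{s,w\pm}$ at the point (\ref{coord}) are
$$
e^{-2\pi isw'\chi}\,\rr_\mu(\alpha)\,e^{2\pi isw'\chi}\qquad\textrm{and}\qquad e^{-2\pi iws'\chi}\,\rr^!_\nu(\zeta)\,e^{2\pi iws'\chi}.
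$$
So the leading part of (\ref{flat}) is the relation (C) with $\omega=e^{2\pi i(sw'-ws')}$, and this number satisfies $\omega^{\mu\nu}=1$. Every triple $\mu,\nu,\omega$ occurs: take $w=0$, $w'=1/\mu$, $s=j/\nu$ and $s'=1/\nu$. Thus (ii) implies (C). It implies (F) by Proposition \ref{RH} and Lemma \ref{first}.

Now assume (iii). We prove (\ref{flat}) modulo $h^k$ by induction on $k$. For $k=1$ both sides equal $1$. Suppose it holds modulo $h^k$ at all vertices, and define $\Omega=\Omega^{s,w}$ by
$$
B^{s,w-}R^{s-,w}-R^{s+,w}B^{s,w+}=h^k\,\Omega+O(h^{k+1}).
$$
The matrix $\ul\Omega$ is a function of $x,y$ which does not depend on $q$. We show that it vanishes, working modulo $h^{k+1}$.

\subsection{}
{\it The double principal parts of $\Omega$ vanish.} Let $D^!(z)$ be the matrix $D$ of $\X^!$, and consider
$$
\cM=T^!(z,a^{-1})^\top\,D^!(z)\;T(z,a)\;D(a)\,T(z^{-1},a)^\top .
$$
Modulo scalars, the quadratic form of $D$ is $h\log\det N^+=-Q(z,a)-Q(z^{-1},a)$. Since $Q+Q^!$ is scalar, that of $D^!$ is $Q(z,a)+Q(z,a^{-1})$. So under shifts and modular substitutions the diagonal factors inside $\cM$ cancel. We get $\cM\mapsto D_1\cM D_2$ with holomorphic diagonal matrices $D_1,D_2$. At $h=0$ these are the same factors as for $T$.

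Near a vertex write $R=R^{s-,w}$ and $B=B^{s,w-}$. Lemma \ref{local}(b) for both varieties gives
$$
\cM=\check U^!\,B\,U_0\,R\,\check U,\qquad U_0=(Z^{s,w-})^{-1}G^!_s\,T\,G_w\,(A^{s-,w})^{-1},
$$
where $\check U^!$ is regular in $z$, while $U_0$ and $\check U$ are regular in $a$. Choose holomorphic lifts of the four matrices in (\ref{corner}) to order $h^k$. Then
$$
U_0=g^!g+h^ke_1,\qquad gR=R\check g+h^ke_2,\qquad Bg^!=\check g^!B+h^ke_3,
$$
where $e_1,e_3$ are regular in $a$ and $e_2$ is regular in $z$. All factors equal $1$ at $h=0$, so
\begin{equation}\label{split}
\cM=\cM_1\cM_2+h^k\Omega,
\end{equation}
where $\cM_1=\check U^!\check g^!R^{s+,w}+h^ke_2$ is regular in $z$, and $\cM_2=B^{s,w+}\check g\check U+h^k(e_1+e_3)$ is regular in $a$.

Suppose that $\cM=\cM_1'\cM_2'+h^k\Omega'$ is another such decomposition at a torsion point, with $\cM_i'=1$ at $h=0$. Then
$$
h^k(\Omega-\Omega')=\cM_1^{-1}\cM_1'-\cM_2(\cM_2')^{-1},
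$$
and the right side has no double principal part. So the double principal parts of $\Omega$ are determined by $\cM$. The transformation law of $\cM$ takes decompositions (\ref{split}) to decompositions of the same kind. Hence these double principal parts have weight $k$.

If one of them were nonzero, then by Lemma \ref{rigid}(a) it would contain a term of total order $k$. But the terms of order $k$ belong to the leading part of (\ref{flat}). They vanish by (C) and Section \ref{leading}.

\subsection{}
{\it The matrix $\ul\Omega$ is constant.} It is a finite sum of products of a rational function of $x^{1/N}$ and a rational function of $y^{1/N}$, each bounded at $0$ and $\infty$. It has no double principal parts. By partial fractions, it is a function of $x$ plus a function of $y$.

We know that $V\equiv W$ and $\check V\equiv\check W$ modulo $h^k$. So (\ref{bdry}) and (\ref{bdryB}) give, at $x=0$,
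\begin{equation}\label{const}
h^k\,\ul\Omega=(\ul V-\ul W)-(\ul{\check V}-\ul{\check W}).
\end{equation}
The right side is independent of $y$. By symmetry, the value of $\ul\Omega$ at $y=0$ is independent of $x$. Hence (\ref{const}) holds identically. In particular $\Omega$ has no entries of degree zero.

\subsection{}
{\it The constant vanishes.} For $s$ regular and $w$ a wall, define $\rho^{s,w}$ to be zero in degree zero, and in degree $n\ne0$ put
$$
\rho^{s,w}=\frac1{1-y^{-n}}\sum_{s-1<s'<s}\Omega^{s',w}.
$$
In degree $n$, the matrix $\Omega^{s',w}$ is a constant multiple of $z^{nw}y^{ns'}$, and $\Omega^{s'-1,w}=y^{-n}\Omega^{s',w}$ by (R2). Hence $\rho^{s+,w}-\rho^{s-,w}=\Omega^{s,w}$ at each vertex, and $y^{-ns}\rho^{s,w}\to0$ as $y\to0,\infty$.

Let $\rho_+$ and $\rho_-$ be the parts of positive and negative degree. Replace $A$ by $A+h^k\rho_+$ and $\check A$ by $\check A+h^k\rho_-$, and leave the data of $\X^!$ unchanged. The new matrices satisfy (R1)--(R3). The matrix $R$ becomes $R+h^k\rho$, so (\ref{flat}) now holds modulo $h^{k+1}$.

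For $|z|=|q|^s$, the sum $\phi=\sum_w\rho_+^{s,w}$ over all walls converges in both directions, by the computation that gave (\ref{est}). The matrix $T+h^k\phi$ has the properties in Remark \ref{axioms} with respect to the new $A$. Proposition \ref{RH} therefore gives
$$
T^!\equiv T+h^k\phi\mod h^{k+1}.
$$
So $\phi$ is the lowest coefficient of $T^!-T$, and it has weight $k$. Its poles on $|a|=|q|^w$ are those of $\rho_+^{s,w}$. They are simple, with residues $z^{w\chi}\varkappa z^{-w\chi}$, where $\varkappa$ is independent of $z$ and $q$. For $k>1$ the residues vanish by Lemma \ref{rigid}(b). For $k=1$ they vanish by (F) and Lemma \ref{first}.

Thus $\rho_+^{s,w}$ is a Laurent polynomial in $y$, and $y^{-ns}\rho_+^{s,w}\to0$ at both ends. So $\rho_+=0$, and $\Omega$ has no entries of positive degree. By (\ref{const}), $V\equiv W$ modulo $h^{k+1}$ at every vertex. By (\ref{flip}), also $\check V\equiv\check W$. Hence $\Omega=0$. This completes the induction and the proof of Theorem \ref{main}. \qed

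\medskip
Together with Lemma \ref{first}, the theorem gives a converse to the result of \cite{KS}.

\begin{Corollary}\label{converse}
For a dual pair satisfying {\rm(C)}, the following are equivalent: the exact factorization {\rm(\ref{product})}, mirror symmetry {\rm(\ref{MS})}, the wall identity {\rm(\ref{wall})}, and the wall identity modulo $h^2$.
\end{Corollary}

\section{Pairs of minuscule type}\label{secmin}

\subsection{}
In this section we use the full tori, with character lattices $\bA^\wedge$ and $\bK^\wedge$. The weights of all line bundles at $p$ define $\bchi_p\in\bK^\wedge\otimes\bA^\wedge$, and $\chi_p=\langle\bchi_p,\theta\otimes\sigma\rangle$. The $\bA$-weights of the spaces $N_p^+$ are the {\it roots} of $\X$. We denote roots of $\X$ by $\beta\in\bA^\wedge$ and roots of $\X^!$ by $\gamma\in\bK^\wedge$.

\begin{Definition}
A dual pair is of {\it minuscule type} if the elements $\bchi_p$ are distinct and both varieties have the following property. Every root $\beta$ is primitive, and every component of $\X^{\ker\beta}$ is a symplectic resolution whose algebra of functions is generated by elements of weights $0,\pm\beta$.
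\end{Definition}

For $T^*(G/B)$ these components are copies of $T^*\mathbb P^1$. For smooth hypertoric varieties they are points, planes and resolved $A_m$-surfaces.

\begin{Theorem}\label{minthm}
For a pair of minuscule type, {\rm(F)} implies {\rm(C)}. Hence for such a pair the exact factorization, mirror symmetry, the wall identity, and the wall identity modulo $h^2$ are all equivalent.
\end{Theorem}

Each of the four statements implies (F), by Theorem \ref{main} and Lemma \ref{first}. So it suffices to prove the first assertion.

\subsection{}
Let $\br_\beta$ be the cohomological $R$-matrix of $\X^{\ker\beta}$. It is a symmetric matrix which depends on $h/\beta$. We use three results of Maulik and Okounkov.
\begin{itemize}
\item[(M1)] The transition matrix between the stable bases of two adjacent chambers separated by $\beta=0$ is $\br_\beta$ \cite[Sections 3.6, 4.1]{MO}. So $\rr_\mu$ is an ordered product of the $\br_\beta$ with $\mu\,|\,\langle\beta,\sigma\rangle$, evaluated at $\beta=\langle\beta,\sigma\rangle\alpha$.
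\item[(M2)] On a symplectic resolution, each coefficient of the purely quantum part of quantum multiplication by a divisor is $h$ times a Steinberg correspondence. In the stable basis such a correspondence is a constant matrix which commutes with the $R$-matrix \cite[Section 4.6, Chapter 7]{MO}.
\item[(M3)] Suppose the functions on a symplectic resolution are generated in weights $0,\pm1$ for a Hamiltonian $\CC^\times$-action. Then in the stable basis, quantum multiplication by a divisor commutes with the product of the $R$-matrix and a diagonal matrix $\mathsf x^{\eta}$. Here $\mathsf x$ is the Novikov variable, modified by signs, and $\pm\eta_p$ is the functional giving the $\CC^\times$-weights of line bundles at $p$ \cite[Chapters 8, 9]{MO}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{minthm}]
Write $\br_\beta=1+\frac h\beta e_\beta+O(h^2)$. Then
$$
e_\beta=d_\beta-\sum_\gamma S_{\gamma\beta},\qquad S_{\gamma\beta}=t_{\gamma\beta}+t_{\gamma\beta}^\top .
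$$
Here $d_\beta$ is half the dimension of the component of $\X^{\ker\beta}$, the class $\gamma$ is effective, and $t_{\gamma\beta}$ has only entries with $\bchi_p-\bchi_r=\gamma\otimes\beta$. By (M1), $t_{c,v}$ is the sum of the $t_{\gamma\beta}$ with $\langle\gamma,\theta\rangle=c$ and $\langle\beta,\sigma\rangle=v$. The tensor $\gamma\otimes\beta$ and the number $\langle\beta,\sigma\rangle$ determine $\gamma$ and $\beta$. So (F) implies that only roots $\gamma$ of $\X^!$ occur, and that
$$
\br^!_\gamma=1+\frac h\gamma e^!_\gamma+O(h^2),\qquad e^!_\gamma=d^!_\gamma+\sum_\beta S_{\gamma\beta},
$$
where $d^!_\gamma$ includes the sign from $\hbar^!=\hbar^{\pm1}$. Fix $\beta$ and $\gamma$. We grade matrices ``modulo $\beta$'' by the image of $\bchi_p-\bchi_r$ in $\bK^\wedge\otimes(\bA^\wedge/\ZZ\beta)$, and similarly modulo $\gamma$.

\smallskip
{\it Step 1.} In the stable basis of any chamber, the matrix of $c_1(\cL)$ is a polynomial of degree one. So it is determined by the first order term of the restriction matrix, which is given by (M1). It equals
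\begin{equation}\label{chev}
c_1(\cL)|_{\X^\bA}+h\sum_{\gamma',\beta'}\langle\gamma',\theta\rangle\,t^*_{\gamma'\beta'},
\end{equation}
where $t^*=t$ if $\beta'$ is positive on the chamber, and $t^*=t^\top$ otherwise. The matrix $\br_\beta$ intertwines the matrices (\ref{chev}) of two adjacent chambers, and it has degree zero modulo $\beta$. So it commutes with each of their common components of nonzero degree modulo $\beta$. Roots are primitive, so such a degree determines $\gamma'$. Since $\br_\beta$ is symmetric, we obtain the first of the relations
\begin{equation}\label{step1}
\Big[\br_\beta,\sum_{\beta'\ne\beta}S_{\gamma\beta'}\Big]=0,\qquad [\br^!_\gamma,S']=0,\quad\textrm{where } S'=\sum_{\gamma'\ne\gamma}S_{\gamma'\beta}.
\end{equation}
The second follows by symmetry.

\smallskip
{\it Step 2.} Apply (M3) to the components of $\X^{\ker\beta}$ and take the term of first order in $h$. It shows that off the diagonal, the purely quantum part of multiplication by $c_1(\cL)$ is
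$$
\pm h\sum_{\gamma'}\langle\gamma',\theta\rangle\frac{\mathsf x^{\gamma'}}{1-\mathsf x^{\gamma'}}\,S_{\gamma'\beta}.
$$
Here we use that the $\bchi_p$ are distinct. Take the coefficient of $\mathsf x^\gamma$. By (M2), there is a diagonal matrix $d$ such that $[\br_\beta,S_{\gamma\beta}+d]=0$.

We claim that $d$ may be replaced by $d^!_\gamma$. At first order the last relation reads $[S_{\gamma\beta}+d,\,S_{\gamma\beta}+S']=0$. Separating degrees modulo $\gamma$ gives $[d,S_{\gamma\beta}]=0$ and $[S_{\gamma\beta}+d,S']=0$. On the other hand, (\ref{step1}) gives $[e^!_\gamma,S']=0$, whose part of degree zero modulo $\beta$ is $[S_{\gamma\beta}+d^!_\gamma,S']=0$. Also $[d^!_\gamma,S_{\gamma\beta}]=0$, since $d^!_\gamma$ is constant on the components of $(\X^!)^{\ker\gamma}$.

So the diagonal matrix $d-d^!_\gamma$ commutes with every $t_{\gamma'\beta}$. The restriction matrix of $\X^{\ker\beta}$ is the unique unipotent matrix diagonalizing the analogue of (\ref{chev}) for this variety. Hence $d-d^!_\gamma$ commutes with it, and with $\br_\beta$. This proves the claim. Using (\ref{step1}) and symmetry, we get
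\begin{equation}\label{howe}
[\br_\beta,S_{\gamma\beta}+d^!_\gamma]=0,\qquad [\br_\beta,e^!_\gamma]=0,\qquad [\br^!_\gamma,e_\beta]=0 .
\end{equation}

\smallskip
{\it Step 3.} We show that $\br_\beta$ and $\br^!_\gamma$ commute. For this step choose $\sigma,\theta$ so that the numbers $\chi_p$ are distinct, and put $\beta=\langle\beta,\sigma\rangle\alpha$, $\gamma=\langle\gamma,\theta\rangle\zeta$. Formula (\ref{chev}) for $\X^{\ker\beta}$ gives
$$
\Big(\chi\alpha+h\ell+h\sum_{\gamma'}\langle\gamma',\theta\rangle t_{\gamma'\beta}\Big)\br_\beta=\br_\beta\Big(\chi\alpha+h\ell+h\sum_{\gamma'}\langle\gamma',\theta\rangle t^\top_{\gamma'\beta}\Big).
$$
The coefficient of $h\log z$ in $Q+Q^!$ shows that $\ell=\frac12\sum\langle\gamma',\theta\rangle d^!_{\gamma'}$ up to a scalar. Subtract $\frac h2\sum\langle\gamma',\theta\rangle(S_{\gamma'\beta}+d^!_{\gamma'})$ from both brackets, as (\ref{howe}) allows. With $\partial=\frac h{2\beta}\,\mathrm{ad}\,e_\beta$, the result says that $\br_\beta$ conjugates $(1-\partial)\chi$ into $(1+\partial)\chi$. By symmetry, the same holds for $\br^!_\gamma$ and $\partial^!=\frac h{2\gamma}\,\mathrm{ad}\,e^!_\gamma$.

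By (\ref{howe}), $\partial$ commutes with $\partial^!$ and with conjugation by $\br^!_\gamma$, and $\partial^!$ commutes with conjugation by $\br_\beta$. So both $\br_\beta\br^!_\gamma$ and $\br^!_\gamma\br_\beta$ conjugate $(1-\partial)(1-\partial^!)\chi$ into $(1+\partial)(1+\partial^!)\chi$. The lowest coefficient in $h$ of $[\br_\beta,\br^!_\gamma]$ therefore commutes with $\chi$, so it is diagonal. It is also antisymmetric. Hence $[\br_\beta,\br^!_\gamma]=0$.

\smallskip
{\it Step 4.} Return to the original $\sigma,\theta$. Let $\mu\,|\,\langle\beta,\sigma\rangle$, $\nu\,|\,\langle\gamma,\theta\rangle$ and $\omega^{\mu\nu}=1$. The differences $\bchi_p-\bchi_r$ occurring in $\br^!_\gamma$ lie in $\gamma\otimes\bA^\wedge$, and those occurring in $\br_\beta$ lie in $\bK^\wedge\otimes\beta$. These lattices meet in $\ZZ\,\gamma\otimes\beta$, where the character $\omega^{\langle\cdot,\theta\otimes\sigma\rangle}$ is trivial. So some character $\psi$ of $\bK^\wedge\otimes\bA^\wedge$ agrees with it on the first lattice and is trivial on the second. Conjugating the result of Step 3 by $\psi(\bchi)$ gives $[\br_\beta,\omega^\chi\br^!_\gamma\omega^{-\chi}]=0$. Now (C) follows from (M1).
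\end{proof}

\section{Application: the Hilbert scheme of the plane}\label{sechilb}

\subsection{}
Let $\X=\Hilb^n(\CC^2)$, where the coordinate functions on $\CC^2$ have weights $q_1=a\hbar^{1/2}$ and $q_2=a^{-1}\hbar^{1/2}$. For $n\ge2$ it has non-primitive roots, so Theorem \ref{minthm} does not apply. Let $\cV$ be the tautological bundle, and take
$$
\cL=\det\cV,\qquad T^{1/2}=\cV+(q_1^{-1}-1)\,\cV\otimes\cV^\vee .
$$
The fixed points are the partitions $\lambda$ of $n$. With $\mathsf n(\lambda)=\sum(i-1)\lambda_i$, we have
$$
\cL|_\lambda=q_1^{\mathsf n(\lambda')}q_2^{\mathsf n(\lambda)},\qquad N^+_\lambda=\sum_{\square\in\lambda}q_1^{\mathrm{arm}(\square)}q_2^{-\mathrm{leg}(\square)-1}.
$$
So $\chi=\mathsf n(\lambda')-\mathsf n(\lambda)$ is the sum of contents, $2\ell=\mathsf n(\lambda')+\mathsf n(\lambda)$, and up to a scalar
$$
Q=\chi\,(\log z\log a-h^2/4)+\ell\,h\,(\log z-\log a).
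$$
This changes sign under $z\leftrightarrow a$, $\lambda\leftrightarrow\lambda'$. Hence $\X$ and $\X^!=\X$ form a dual pair, with $\hbar^!=\hbar$ and the bijection $\lambda\mapsto\lambda'$. On both sides we conjugate all matrices by $(-1)^{\rk\ind}$.

\subsection{}
We regard matrices as operators on symmetric functions of degree $n$, written in the Schur basis. For $v>0$ let $J_{-v}=p_v$ and $J_v=v\,\partial/\partial p_v$.

\begin{Proposition}\label{hilbR}
For every $\mu\ge1$,
$$
\rr_\mu(\alpha)=\Big(\frac{\alpha+h/2}{\alpha-h/2}\Big)^{\mathsf N_\mu},\qquad \mathsf N_\mu=\sum_{\mu|v}\frac1v\,J_{-v}J_v .
$$
\end{Proposition}

\begin{proof}
We use the relation between stable bases and Macdonald polynomials discussed in \cite{GN}. Expand the Schur functions as $s_\lambda=\sum_\eta K_{\lambda\eta}P_\eta$, where $P_\eta$ is the Macdonald polynomial with parameters $(q_1,q_2^{-1})$. At $h=0$ the parameters coincide, so $K=1$.

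The equivalence of \cite{BKR,Ha} is linear over the functions on $\mathrm{Sym}^n\CC^2$. It sends the class of the fixed point $\eta$ to the modified Macdonald polynomial
$$
q_2^{\mathsf n(\eta)}\prod_{u\in N^+_\eta}(1-u)\cdot P_\eta\Big[\frac X{1-q_2^{-1}}\Big].
$$
The attracting set consists of the subschemes supported on one coordinate axis. So the classes supported on it have a basis given by the irreducible representations of $S_n$, tensored with the functions on the $n$-th power of that axis. Up to a common monomial and relabelling, their characters are $s_\lambda[X/(1-q_2^{-1})]$. By localization, such a class restricts at $\eta$ to
$$
K_{\lambda\eta}\,\frac{\prod_{u\in T_\eta\X}(1-u^{-1})}{q_2^{\mathsf n(\eta)}\prod_{u\in N^+_\eta}(1-u)}=K_{\lambda\eta}\;\ah(N^-_\eta)\,(\det T^{1/2}_\eta)^{-1/2}\cdot\mathrm{const},
$$
where the constant is a monomial independent of $\lambda,\eta$. The stable envelopes are another basis of the same module. Hence $\cA^s_0=UK$ with a Laurent polynomial matrix $U$, and $U=1$ at $h=0$. By Lemma \ref{local}(a), $\rr_\mu$ is the leading part of $K\Delta_0K^\top$ at a primitive $\mu$-th root of unity.

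By \cite[VI.6]{Mac}, the entries of $\Delta_0$ are the norms $\langle P_\eta,P_\eta\rangle$. So $K\Delta_0K^\top$ is the Gram matrix of the Schur functions for the Macdonald scalar product. This is the matrix of the algebra automorphism
$$
p_v\longmapsto\frac{1-a^v\hbar^{v/2}}{1-a^v\hbar^{-v/2}}\;p_v .
$$
The leading part of this factor is $(\alpha+h/2)/(\alpha-h/2)$ if $\mu|v$, and $1$ otherwise.
\end{proof}

\subsection{}
\begin{Theorem}
For $\X=\X^!=\Hilb^n(\CC^2)$ and every $n$, conditions {\rm(F)} and {\rm(C)} hold. Hence the elliptic stable envelope of $\X$ is given by the product {\rm(\ref{product})} of $K$-theoretic $R$-matrices of cyclic quiver varieties.
\end{Theorem}

\begin{proof}
We use free fermions. Put $E_{i,j}=\psi_i\psi^*_j$ for half-integers $i\ne j$. Then $J_{-v}=\sum_iE_{i+v,i}$ for all $v\neq0$, and $E_{i,j}$ has degree $(i^2-j^2)/2$. By Proposition \ref{hilbR}, $-t_{c,v}$ is the part of $J_{-v}J_v$ of degree $cv$:
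$$
t_{c,v}=-\sum_i\psi_{i+c+v}\,\psi^*_{i+c}\,\psi_i\,\psi^*_{i+v}.
$$
This is antisymmetric in $c$ and $v$. The matrix $J_{-c}J_c$ is symmetric and is unchanged by the relabelling $\lambda\mapsto\lambda'$, which reverses degrees. Hence $(t^!_{v,c})^\top=t_{v,c}=-t_{c,v}$, which is (F).

For the same reason, $\rr^!_\nu$ is a function of $\mathsf N_\nu$. So for (C) it suffices to show that $J_{-v}J_v$ commutes with $\omega^\chi J_{-c}J_c\,\omega^{-\chi}$ whenever $\omega^{cv}=1$. If $\omega^c=1$, the second operator is $J_{-c}J_c$, and the claim is clear. Otherwise, note that $\omega^\chi J_{\mp c}\,\omega^{-\chi}$ is proportional to
$$
\sum_i\omega^{\pm c(i-1/2)}E_{i\pm c,i}.
$$
The coefficients have period $v$ in $i$, so the commutators of these operators with $J_v$ and $J_{-v}$ are scalars. Such a scalar can be nonzero only if $c=v$. In that case it is proportional to a sum of $v$ consecutive powers of the nontrivial $v$-th root of unity $\omega^c$, so it vanishes. This proves (C), and Theorem \ref{main} applies.
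\end{proof}

\begin{Remark}
The self-duality of $\Hilb^n(\CC^2)$ is an input in \cite{KS}, where it is used to derive the conjectures of \cite{GN}. We have not used it. Both (\ref{MS}) and the wall identity (\ref{wall}) for the Hilbert scheme follow from the last assertion of Theorem \ref{main}.
\end{Remark}

\end{document}
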